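# Irrational manifolds with positive holomorphic sectional curvature

Claude

*Autonomous unpublished manuscript*

## Abstract

By theorems of Hitchin and S. Zhang, a compact complex surface is rational if and only if it has a Kähler metric of positive holomorphic sectional curvature. Hitchin and Yau raised the question of characterizing rationality by such a curvature condition. We show that this characterization fails in higher dimensions. In every dimension $n\ge 12$ there is a projective manifold that has a Kähler metric of positive holomorphic sectional curvature and is not stably rational. There is also a manifold with such a metric that violates the integral Hodge conjecture. The main ingredient is a way to resolve certain quotient singularities while keeping the holomorphic sectional curvature positive.

## 1. Introduction

Write $H$ for the holomorphic sectional curvature of a Kähler metric. The structure theorems of Matsumura [Ma] for $H\ge0$, and of Chu–Lee–Zhu [CLZ] for the mixed curvature $\alpha\,\mathrm{Ric}+\beta H\geq 0$, decompose the universal cover of a compact manifold into a flat part and a compact, simply connected, projective part. It remains to understand which projective manifolds can occur. For $\mathrm{Ric}>0$ they are the Fano manifolds. For $H>0$ the best previous results are the following.

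* A compact Kähler surface with $H>0$ is rational (Hitchin [Hi]). Conversely, every rational surface has such a metric (S. Zhang [Zh]).
* In every dimension, $H>0$ implies projective and rationally connected (Heier–Wong [HW] in the projective case, X. Yang [Ya] in general).
* Metrics with $H>0$ exist on projective bundles over manifolds with $H>0$ (Alvarez–Heier–Zheng [AHZ]), on projective toric manifolds and their iterated blow-ups at points [Zh], and on all generalized flag manifolds (Li–Petersen [LP]).

Following Hitchin, Yau asked whether $H>0$ can be used to characterize rationality; see [Yau, Problem 67] and the account in [Zh, §1]. The constructions above produce only rational manifolds. Zhang points out that the position of $H>0$ in the chain

$$\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{unirational}\Rightarrow\text{rationally connected}$$

is unknown. To my knowledge, no irrational manifold with $H>0$ was known in any dimension.

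**Theorem A.** *For every $n\ge12$ there is a projective $n$-fold $X$ that has a Kähler metric with $H>0$ and satisfies $(\mathbb Z/2)^2\subset H^3(X,\mathbb Z)$. In particular, $X$ is not stably rational, and is not even homotopy equivalent to a stably rational projective manifold.*

*More generally, for each prime $p$, the same holds with $(\mathbb Z/p)^2$ in every dimension $n\ge(p^2-1)(p+2)$.*

**Theorem B.** *There is a projective manifold that has a Kähler metric with $H>0$ and a non-algebraic integral Hodge class of degree $4$.*

By compactness, these metrics also have $\alpha\,\mathrm{Ric}+\beta H>0$ when $\beta>0$ and $|\alpha|/\beta$ is small.

Our manifolds are unirational. We do not settle Yau's questions of whether $H>0$ implies unirationality and whether it survives arbitrary blow-ups. We also do not know whether Theorem A holds in dimensions $3$ to $11$.

### The main construction

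Let $p$ be a prime, $\zeta=e^{2\pi\sqrt{-1}/p}$, and $A$ a finite $\mathbb F_p$-vector space of dimension at least $3$. Let $\alpha_i,\beta_i\in A^*$ for $1\le i\le m$. Then $A$ acts on $Y_0=(\mathbb P^{p-1})^m$, with homogeneous coordinates $t_{i,s}$ ($s\in\mathbb F_p$), by

$$(a\cdot t)_{i,s}=\zeta^{\beta_i(a)s}\,t_{i,\,s-\alpha_i(a)}.\tag{1}$$

Call the action *separating* if the following holds.

> **(S)** For all linearly independent $a,b\in A$ there is an $i$ with $\alpha_i(a)=0$, $\beta_i(a)\ne0$ and $\alpha_i(b)\neq0$.

**Theorem C.** *If the action is separating, then $Y_0/A$ is birational to a projective manifold that has a Kähler metric with $H>0$.*

The orbifold $Y_0/A$ obviously has $H>0$, so the difficulty lies in its singularities. The usual method of gluing in a small asymptotically locally Euclidean resolution is not available. For instance, on the blow-up of $\mathbb C^k/\pm1$ with $k\geq 2$, the function $z_1^2$ has zeros of order three but would grow only quadratically. When $H\ge0$, this is excluded by G. Liu's three-circle theorem [Li].

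We use two other ideas.

1. For toric metrics, $H>0$ follows from a family of inequalities that are *linear* in the symplectic potential (§2). Cut-off errors can then be absorbed by collapsing a circle, as in a Cheeger deformation [Ch].
2. Condition (S) gives a new toric model in which each fixed locus of $A$ is the vertex locus of a cone with a large unitary symmetry group (§§3–4). This symmetry conjugates the local stabilizer into the torus. Each singularity can then be resolved torically, *for a torus that depends on the singularity* (§5).

The irrationality of $Y_0/A$ is proved in §6 by the method of Saltman [Sa] and Bogomolov [Bo]. Theorem B also uses results of Peyre and of Colliot-Thélène–Voisin (§7).

## 2. A linear criterion for toric metrics

### 2.1. Symplectic potentials

We recall the Guillemin–Abreu formalism [Gu, Ab]. See [BGL] for singular varieties and [CLS] for toric geometry.

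Let $N$ be a lattice, $M$ its dual, and $T=N\otimes\mathbb C^*$. Let $P=\{L_1\ge0,\dots,L_d\ge0\}\subset M_{\mathbb R}$ be a full-dimensional rational polytope. Here the affine functions $L_k$ define the facets and have primitive slopes $dL_k\in N$.

Let $Y_P$ be the projective toric variety of $P$, and $O_F$ the orbit of a face $F$. A point $x\in P$ is *smooth* if the slopes of the $L_k$ vanishing at $x$ form part of a basis of $N$. Such points correspond to the smooth locus of $Y_P$.

The map $t\mapsto\log|t|^2$ induces $\operatorname{Log}:O_F\to N_{\mathbb R}/\langle dL_k:L_k|_F=0\rangle$. The target is the dual of the tangent space of $F$. Put

$$h(t)=t\log t-t,\qquad u_P=\sum_k h(L_k).$$

We define $u_P$ in the same way for unbounded polyhedra.

The variety $Y_P$ is a Kähler quotient of $\mathbb C^d$:

$$Y_P=S_P/\mathcal K,\qquad S_P=\{z\in\mathbb C^d:\ (|z_k|^2)_k=(L_k(x))_k\text{ for some }x\in P\}.\tag{2}$$

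Here $\mathcal K$ is the kernel of the map $(S^1)^d\to T$ given by the slopes $dL_k$. The moment map is $\mu_P([z])=x$, and $\operatorname{Log}=d(u_P|_F)\circ\mu_P$ on $O_F$. The quotient Kähler form $\omega_P$ is defined on the smooth locus. On $T$ it equals $\sum dx_j\wedge d\theta_j$, where the $\theta_j$ are the angular coordinates.

Call $u=u_P+g$ *admissible* if $g$ is smooth near $P$ and $D^2u$ is bounded below by a positive definite form on the interior of $P$. Define

$$\Psi(q)=\exp\!\big(\tfrac12dg(\mu_P(q))\big)\cdot q,\qquad \mu_u=\mu_P\circ\Psi^{-1},\qquad\omega_u=(\Psi^{-1})^*\omega_P.\tag{3}$$

To see that this makes sense, note that $u|_F$ is strictly convex and its gradient blows up at $\partial F$. Hence $d(u|_F)$ is a diffeomorphism from the interior of $F$ onto the dual space. So $\Psi$ restricts to a diffeomorphism of every orbit, and is a homeomorphism of $Y_P$. At a smooth point it multiplies the toric coordinates normal to the orbit by positive smooth functions, so it is a local diffeomorphism there.

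By construction,

$$\operatorname{Log}=d(u|_F)\circ\mu_u\ \text{ on }O_F,\qquad \omega_u=\sqrt{-1}\,\partial\bar\partial(\varphi\circ\operatorname{Log})\ \text{ on }T,\tag{4}$$

where $\varphi$ is the Legendre transform of $u$. The form $\omega_u$ is symplectic on the smooth locus and Kähler on $T$. It is therefore Kähler on the smooth locus.

Formula (4) shows that the construction is **local**. For a relatively open set $\Omega\subset P$, the set $\mu_u^{-1}(\Omega)$ and its metric depend only on $\Omega$ and $u|_\Omega$.

### 2.2. The criterion

Fix a Euclidean norm on $M_{\mathbb R}$. For $v\in M_{\mathbb C}$ and $w\in M_{\mathbb R}$, set

$$Q_u(v,w)=D^4u(v,\bar v,v,\bar v)+4D^3u(v,\bar v,w)+2D^2u(w,w),\qquad e(v,w)=|v|^4+|w|^2.$$

The expression $Q_u$ is linear in $u$ and vanishes when $u$ is affine. Both $Q_u$ and $e$ have degree $4$ under $(v,w)\mapsto(tv,t^2w)$.

We say that $u$ is **positive on $\Omega$** if there is $\kappa>0$ such that $Q_u\ge\kappa e$ at all points of $\Omega$ in the interior of the polyhedron. Taking $v=0$ shows that $D^2u$ is then uniformly positive definite there.

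Let $L$ be affine and positive. From $h''=1/t$, $h'''=-1/t^2$ and $h''''=2/t^3$ we get the basic identity

$$Q_{h(L)}(v,w)=\frac2L\,\delta_L^2\ \ge 0,\qquad \delta_L:=dL(w)-\frac{|dL(v)|^2}{L}.\tag{5}$$

**Lemma 2.1.** *Let $u$ be admissible on $P$ and positive on a relatively open set $\Omega\subset P$. Then $\omega_u$ has $H>0$ at every smooth point of $\mu_u^{-1}(\Omega)$.*

*Proof.* In logarithmic coordinates on $T$, the metric is $D^2\varphi$. For a $(1,0)$-vector $\xi$,

$$R(\xi,\bar\xi,\xi,\bar\xi)=-D^4\varphi(\xi,\bar\xi,\xi,\bar\xi)+|D^3\varphi(\xi,\xi,\cdot)|^2_{(D^2\varphi)^{-1}}.$$

Given vectors $\xi_j$, put $v_j=D^2\varphi\cdot\xi_j$ and $b_{jk}=D^3u(v_j,v_k,\cdot)$. Let $\langle\,,\rangle$ be the complex bilinear pairing given by $(D^2u)^{-1}$. Differentiating $D^2\varphi(du(x))=D^2u(x)^{-1}$ gives

$$D^3\varphi(\xi_1,\xi_2,\xi_3)=-D^3u(v_1,v_2,v_3),$$

$$D^4\varphi(\xi_1,\dots,\xi_4)=-D^4u(v_1,\dots,v_4)+\langle b_{12},b_{34}\rangle+\langle b_{13},b_{24}\rangle+\langle b_{14},b_{23}\rangle.$$

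Let $v=D^2\varphi\cdot\xi$, and let $b=D^3u(v,\bar v,\cdot)$, which is a real covector. The terms containing $D^3u(v,v,\cdot)$ cancel, and we obtain

$$R(\xi,\bar\xi,\xi,\bar\xi)=D^4u(v,\bar v,v,\bar v)-2\langle b,b\rangle=\min_w Q_u(v,w),\qquad|\xi|^2=D^2u(v,\bar v).\tag{6}$$

Since $u-u_P$ is smooth, on $\Omega$ we have $Q_{u_P}\le Q_u+Ce\le C'Q_u$. By (5), $|\delta_{L_k}|\le CQ_u^{1/2}$. Hence

$$\frac{|dL_k(v)|^2}{L_k}\le|\delta_{L_k}|+|dL_k(w)|\le CQ_u^{1/2}.$$

It follows that

$$D^2u(v,\bar v)=\sum_k\frac{|dL_k(v)|^2}{L_k}+O(|v|^2)\le CQ_u(v,w)^{1/2}$$

for every $w$. By (6), $H\ge C^{-2}$ on $T\cap\mu_u^{-1}(\Omega)$. The bound extends by continuity to all smooth points of $\mu_u^{-1}(\Omega)$. ∎

**Lemma 2.2.** *Let $L_1,\dots,L_d$ be affine functions whose slopes span $N_{\mathbb R}$. Suppose that $\sum c_k\,dL_k=\lambda$ with all $c_k>0$. On any bounded set where all $L_k>0$,*

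$$e(v,w)\le C\Big(\sum_kQ_{h(L_k)}(v,w)+\lambda(w)^2\Big).$$

*In particular, $u_P$ is positive on $P$ for every polytope $P$.*

*Proof.* Let $\mathcal Q$ be the expression in parentheses. By (5), $|\delta_{L_k}|\le C\mathcal Q^{1/2}$. We have

$$\sum_kc_k\frac{|dL_k(v)|^2}{L_k}=\lambda(w)-\sum_kc_k\delta_{L_k}.$$

Each term on the left is nonnegative, so each is $O(\mathcal Q^{1/2})$. Therefore $|dL_k(v)|^2$ and $|dL_k(w)|$ are $O(\mathcal Q^{1/2})$ for all $k$, which proves the inequality. The facet normals of a polytope satisfy such a relation with $\lambda=0$. ∎

For smooth $P$, these two lemmas recover Zhang's theorem [Zh] that the Guillemin metric has $H>0$.

Finally, put

$$f_\rho(t)=h(t+\rho)+h(t+2\rho),\qquad f=f_1.$$

Let $\ell$ be affine. By (5), $Q_{f(\ell)}$ is a positive combination of the squares of two independent linear forms in $d\ell(w)$ and $|d\ell(v)|^2$. Hence there is $\kappa_0>0$ with

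$$Q_{f(\ell)}\ge\kappa_0\big(|d\ell(v)|^4+d\ell(w)^2\big)\quad\text{where }0\le\ell\le4.\tag{7}$$

## 3. A toric model adapted to the action

Assume (S) from now on. The variety $Y_0$ is toric, with lattice $N=(\mathbb Z^p/\mathbb Z(1,\dots,1))^m$ and polytope

$$P_0=\Big\{(x_{i,s}):\ x_{i,s}\ge0,\ \sum_sx_{i,s}=1\text{ for all }i\Big\}.$$

We take the barycentre as origin. An element $a\in A$ acts on $T$ by a lattice automorphism followed by a translation in the compact torus. It acts on $P_0$ by $(a\cdot x)_{i,s}=x_{i,s-\alpha_i(a)}$.

For $a\ne0$, divide the indices into three sets, which depend only on $\langle a\rangle$:

$$I=\{i:\alpha_i(a)\ne0\},\quad J=\{j:\alpha_j(a)=0,\ \beta_j(a)\neq 0\},\quad K=\{k:\alpha_k(a)=\beta_k(a)=0\}.$$

By (S), $I$ is nonempty, and the forms $\alpha_j$ ($j\in J$) have common kernel $\langle a\rangle$. In particular $|J|\ge2$. The fixed set of $a$ in $P_0$ is

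$$\Phi_a=\{x\in P_0:\ x_{i,s}=1/p\text{ for all }i\in I\text{ and all }s\}.$$

Put $\Phi=\bigcup_{a\ne0}\Phi_a$.

A *centre* is a pair $c=(\langle a\rangle,\sigma)$, where $a\neq0$ and $\sigma:J\to\mathbb F_p$ is a map. Define

$$\ell_c=\sum_{j\in J}\sum_{s\ne\sigma(j)}x_{j,s},\qquad Z_c=\Phi_a\cap\{\ell_c=0\},\qquad m_{c,i,s}=2\ell_c+x_{i,s}-\frac1p\quad(i\in I).$$

An element $b\in A$ permutes the centres by $\sigma(j)\mapsto\sigma(j)+\alpha_j(b)$. So the stabilizer of $c$ is exactly $\langle a\rangle$. Consider the $A$-invariant polytope

$$P_1=P_0\cap\bigcap_{c,i,s}\{m_{c,i,s}\ge0\}.$$

If $b\notin\langle a\rangle$, then (S) gives $j\in J$ with $\alpha_j(b)\ne0$. So on $\Phi_b$ we have $\ell_c\ge1-1/p\geq 1/2$, and hence $m_{c,i,s}>0$. On $\Phi_a$ we have $m_{c,i,s}=2\ell_c$. Thus

$$m_{c,i,s}\ge0\text{ on }\Phi,\text{ with equality exactly on }Z_c.\tag{8}$$

The same observation shows that the sets $Z_c$ are pairwise disjoint. By (8), $\Phi\subset P_1$, the barycentre is an interior point of $P_1$, and $P_1$ coincides with $P_0$ near each point of $\Phi\setminus\bigcup Z_c$. Since $\sum_sm_{c,i,s}=2p\ell_c$, we also have $P_1\cap\{\ell_c=0\}=Z_c$. So $Z_c$ is a face of $P_1$.

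**The shape of $P_1$ near $Z_c$.** Use coordinates $(y,x_K)$ with $y=(y_I,y_J)$, where

$$y_I=(x_{i,s}-1/p)_{i\in I,\,s},\qquad y_J=(x_{j,s})_{j\in J,\ s\ne\sigma(j)},\qquad x_K=(x_{k,s})_{k\in K,\,s}.$$

By (8), $P_1$ coincides near $Z_c$ with $\Gamma\times\Pi$. Here $\Pi$ is the product of the simplices indexed by $K$, possibly a point, and $\Gamma=\Gamma_c$ is the cone

$$\Gamma=\{y:\ x_{j,s}\ge0\ \ (j\in J,\ s\ne\sigma(j)),\quad m_{c,i,s}\ge0\ \ (i\in I)\}.$$

The section $\Gamma\cap\{\ell_c=1\}$ is a product of simplices of positive dimension. So the listed functions are exactly the facet functions of $\Gamma$. Moreover,

$$\text{the sum of the facet functions of }\Gamma\text{ is }(1+2p|I|)\,\ell_c.\tag{9}$$

Every point of $\Gamma\setminus\{0\}$ is smooth. Indeed, the $dx_{j,s}$ with $s\ne\sigma(j)$ form a basis of the $J$-part of $N$. For each $i\in I$, at most $p-1$ of the $m_{c,i,s}$ vanish at the point. Modulo the $J$-part, their slopes $dx_{i,s}$ form part of a basis of the $i$-th summand of $N$.

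**Removing the other singularities.** Let $\Sigma$ be the set of non-smooth points of $P_1$ outside $\bigcup Z_c$. By the above, $\Sigma$ is a closed union of faces and is disjoint from $\Phi$.

We use canonical resolution of singularities [BM]. It is a sequence of blow-ups with centres over the singular locus, to which all automorphisms lift. Apply it to the complement in $Y_{P_1}$ of the subvarieties belonging to the faces $Z_c$, and then put those subvarieties back. We obtain a projective toric variety $Y\to Y_{P_1}$ with an $A$-invariant fan. There is an $A$-invariant effective exceptional divisor $E$ such that $-E$ is relatively ample.

Subtract a small positive rational multiple of $E$ from the pulled-back polarization. This shows that $Y=Y_P$ for an $A$-invariant polytope $P$, obtained from $P_1$ by arbitrarily shallow cuts along faces contained in $\Sigma$. We choose the cuts to miss $\Phi$.

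Let $V_c\subset Y$ be the closed toric subvariety of the face $Z_c$. Then $Y\setminus\bigcup V_c$ is smooth. The action of $A$ on $T$ extends to $Y$, so $Y/A$ is birational to $Y_0/A$.

Fix a small rational $r>0$ such that

$$B_c:=P\cap\{\ell_c\le r\}=(\Gamma\cap\{\ell_c\le r\})\times\Pi$$

for every $c$, the sets $B_c$ are pairwise disjoint, and $B_c$ meets no facets of $P$ other than those of $\Gamma\times\Pi$.

**Lemma 3.1.** *The group $A$ acts freely on $Y\setminus\bigcup V_c$.*

*Proof.* Suppose that $a\ne0$ fixes a point $q\notin\bigcup V_c$. Then $x=\mu_P(q)$ lies in $\Phi_a\setminus\bigcup Z_c$. So there are $j\in J$ and $s\ne s'$ with $x_{j,s}>0$ and $x_{j,s'}>0$. Since $P=P_0$ near $x$, the character $t_{j,s}/t_{j,s'}$ is regular and nonzero at $q$. But $a$ multiplies its value by $\zeta^{\beta_j(a)(s-s')}\ne1$, a contradiction. ∎

## 4. Rotating the stabilizer into the torus

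Fix a centre $c=(\langle a\rangle,\sigma)$, and write $\ell=\ell_c$ and $B=B_c$. The polytope $B$ defines a projective toric variety $Y_B$ on which $a$ acts. The toric variety $W$ of $\Gamma\times\Pi$ is an $a$-invariant open subset of both $Y$ and $Y_B$.

In the presentation (2) of $Y_B$, each $i\in I$ contributes a *block* of $p$ coordinates $z_{i,s}$, belonging to the facets $m_{c,i,s}=0$. Let $\mathcal U=\prod_{i\in I}U(p)$ act on these blocks.

**Lemma 4.1.**

1. *The group $\mathcal U$ acts holomorphically on $Y_B$. If $u$ is admissible on $B$ and $u-u_B$ is independent of $y_I$, then $\mathcal U$ preserves $\omega_u$ and $\ell\circ\mu_u$.*
2. *There is $\gamma\in\mathcal U$ such that $\tau=\gamma a\gamma^{-1}$ is an element of order $p$ in the torus of the factor $\Gamma$.*

*Proof.* (1) The block coordinates enter the equations of $S_B$ only through $\sum_s|z_{i,s}|^2=2p\ell$, and $\ell$ is determined by the other coordinates. So $\mathcal U$ preserves $S_B$.

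The exponent of the character $t_{i,s}/t_{i,s'}$ pairs to $1$ with $dm_{c,i,s}$, to $-1$ with $dm_{c,i,s'}$, and to $0$ with all other facet normals of $B$. Hence $\mathcal K$ acts by a scalar on each block, and commutes with $\mathcal U$. Thus $\mathcal U$ acts holomorphically on $Y_B$. It preserves $\omega_B$ and the components $y_J,x_K$ of $\mu_B$.

If $g=u-u_B$ depends only on $(y_J,x_K)$, then $dg\circ\mu_B$ is $\mathcal U$-invariant. Also $\exp(\frac12dg)$ lies in a subtorus that acts only on the non-block coordinates. So the map $\Psi$ in (3) commutes with $\mathcal U$, which proves (1).

(2) The lattice automorphism underlying $a$ permutes the normals within each block and fixes the other normals. The translation part of $a$ lies in the compact torus of the factor $\Gamma$. So $a$ is induced by a unitary matrix that preserves each block, is diagonal on the remaining coordinates, and is trivial on the coordinates not belonging to $\Gamma$. Choose $\gamma$ to diagonalize this matrix on each block. ∎

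The quotient $Y_B/\langle\tau\rangle$ is the toric variety of $B$ for a lattice $N'\supset N$ of index $p$. Only the lattice of the factor $\Gamma$ is enlarged.

Since $\gamma$ preserves $\ell\circ\mu_B$, it preserves $W$ and $V_c$. By Lemma 3.1, $\tau$ acts freely on $W\setminus V_c$. So $\Gamma\setminus\{0\}$ is still smooth for $N'$, and its facet normals are still primitive.

The last normal $-d\ell$ also stays primitive. Otherwise $\tau$ would lie in the one-parameter subgroup of $d\ell$, which commutes with $\mathcal U$. We would then have $a=\tau\in T$, contrary to $I\ne\emptyset$. Hence the function $u_B$ is the same for $N$ and $N'$.

Any fan can be made smooth by star subdivisions that leave its smooth cones unchanged [CLS, Theorem 11.1.9]. Applied to the normal fan of $\Gamma$, this gives a polyhedron

$$\widetilde\Gamma=\Gamma\cap\bigcap_\nu\{n_\nu\ge\varepsilon_\nu\}$$

that is smooth for $N'$. Its new facet normals $n_\nu\in N'$ are primitive linear functions of $y$, positive on $\Gamma\setminus\{0\}$, and the $\varepsilon_\nu$ are positive rationals. After scaling all $\varepsilon_\nu$ by a common factor, we may assume $n_\nu>\varepsilon_\nu$ on $\Gamma\cap\{\ell\ge1\}$.

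We fix $\gamma$ and $\widetilde\Gamma$ for each centre. These choices do not depend on the metric constructed next.

## 5. Proof of Theorem C

Fix a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We first choose a large constant $\Lambda$ and then a small scale $\rho$.

### Step 1. A potential on the resolved cone

For a centre $c$, put

$$g_c=\sum_\nu h(n_\nu-\varepsilon_\nu),\qquad U=u_\Gamma+\Lambda f(\ell),\qquad \widetilde U=U+\chi(\ell)\,g_c.$$

**Claim.** *For large $\Lambda$, the function $U$ is positive on $\Gamma\cap\{\ell\le4\}$, and $\widetilde U$ is positive on $\widetilde\Gamma\cap\{\ell\le4\}$.*

By (9), (7) and Lemma 2.2, there is $\kappa>0$ with $Q_{u_\Gamma+f(\ell)}\ge\kappa e$ on $\Gamma\cap\{\ell\le4\}$. So for $\Lambda\ge1$,

$$Q_U\ge\kappa e+(\Lambda-1)\kappa_0\big(|d\ell(v)|^4+d\ell(w)^2\big).$$

Since $Q_{g_c}\ge0$, this proves the claim except for $\widetilde U$ on the shell $1\le\ell\le2$.

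On that compact shell, $g_c$ is smooth. By the Leibniz rule, $Q_{\chi(\ell)g_c}=\chi(\ell)Q_{g_c}+\mathcal R$, where every term of $\mathcal R$ contains a factor $d\ell(v)$, $d\ell(\bar v)$ or $d\ell(w)$. When $e(v,w)=1$, Young's inequality gives

$$|\mathcal R|\le C_1\big(|d\ell(v)|+|d\ell(w)|\big)\le\frac\kappa2+C_2\big(|d\ell(v)|^4+d\ell(w)^2\big).$$

The constant $C_2$ does not depend on $\Lambda$. By homogeneity, the claim holds once $(\Lambda-1)\kappa_0\ge C_2$.

Fix one $\Lambda$ that works for all centres. **From now on, constants may depend on $\Lambda$ but not on $\rho$.**

For $0<\rho<\min(1,r/8)$, write $v=(v',v'')$ and $w=(w',w'')$ according to the splitting $(y,x_K)$, and put

$$e_\rho=\rho^{-3}|v'|^4+\rho^{-1}|w'|^2+|v''|^4+|w''|^2.$$

For $U_\rho(y)=\rho U(y/\rho)$, the value of $Q_{U_\rho}(v',w')$ at $y$ equals the value of $Q_U(\rho^{-3/4}v',\rho^{-1/2}w')$ at $y/\rho$. The same holds for $\widetilde U_\rho(y)=\rho\widetilde U(y/\rho)$. Also $u_\Pi$ is positive by Lemma 2.2. Hence there is $\kappa_1>0$ such that

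$$Q_{U_\rho+u_\Pi}\ge\kappa_1e_\rho,\qquad Q_{\widetilde U_\rho+u_\Pi}\ge\kappa_1e_\rho\qquad\text{where }\ell\le4\rho,\tag{10}$$

on $\Gamma\times\Pi$ and $\rho\widetilde\Gamma\times\Pi$ respectively. Since $\rho h(t/\rho)=h(t)-t\log\rho$, we have $U_\rho=u_\Gamma+\Lambda f_\rho(\ell)$ up to an affine function.

### Step 2. An invariant metric on $Y$

Consider the $A$-invariant potential

$$u^0=u_P+\Lambda\sum_cf_\rho(\ell_c).$$

It is positive on $P$ by Lemma 2.2 and (5). On $B_c$, write

$$u^0=u_\Gamma+\Lambda f_\rho(\ell_c)+u_\Pi+G_c.$$

The function $G_c$ is a sum of terms $h(L)$ and $\Lambda h(L)$, where each $L$ is affine and bounded below on $B_c$ by a positive constant independent of $\rho$. So $Q_{G_c}\ge0$, and all derivatives of $G_c$ are bounded independently of $\rho$. By (10),

$$Q_{u^0}\ge\kappa_1e_\rho\quad\text{where }\ell_c\le4\rho.\tag{11}$$

To obtain the symmetry of Lemma 4.1, we remove the dependence of $G_c$ on $y_I$. Put

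$$G_c^\flat(y_I,y_J,x_K)=G_c(0,y_J,x_K).$$

Setting $y_I=0$ maps $B_c$ into itself. So $G_c^\flat$ has the same form as $G_c$, and $Q_{G_c^\flat}\ge0$. Define

$$u=u^0-\sum_c\mathcal E_c,\qquad\mathcal E_c=\chi(\ell_c/\rho-2)\,(G_c-G_c^\flat),$$

where $\mathcal E_c$ is extended by zero to $\{\ell_c\ge4\rho\}$. The function $u$ is $A$-invariant.

The function $G_c$ is $a$-invariant. The element $a$ fixes $y_J$ and $x_K$, and has no nonzero invariant linear form in $y_I$. Therefore $\partial_{y_I}G_c=0$ along $y_I=0$. So $G_c-G_c^\flat$ and its first derivatives vanish along $y=0$. Since $|y|\le C\ell_c$ on $\Gamma$, we obtain

$$|D_y^{k}D_{x_K}^{l}\mathcal E_c|\le C\rho^{2-k}\qquad(k+l\le4).$$

Suppose $e_\rho(v,w)=1$. Then $|v'|\le\rho^{3/4}$, $|w'|\le\rho^{1/2}$, and $|v''|,|w''|\le1$. Starting from the bound $C\rho^2$, each derivative of $\mathcal E_c$ along $v$ or $\bar v$ costs at most a factor $\rho^{-1/4}$, and each derivative along $w$ at most $\rho^{-1/2}$. So each of the three terms of $Q_{\mathcal E_c}$ is $O(\rho)$. By homogeneity,

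$$|Q_{\mathcal E_c}|\le C\rho\,e_\rho.$$

Fix a rational $\rho$ with $C\rho\le\kappa_1/2$. By (11), $u$ is positive on $P$, and hence admissible. By Lemma 2.1, $\omega_u$ is an $A$-invariant Kähler metric with $H>0$ on $Y\setminus\bigcup V_c$.

### Step 3. The metric near $V_c$ has unitary symmetry

Fix $c$. Choose a convex function $\psi$ on $[0,r]$ that vanishes on $[0,r/2]$ and for which $\psi(t)-h(r-t)$ is smooth on $[0,r]$. For example, take $\psi''=\eta(t)/(r-t)$ for a cut-off function $\eta\geq0$ that vanishes on $[0,r/2]$ and equals $1$ near $r$. Then

$$\bar u=u_\Gamma+\Lambda f_\rho(\ell)+u_\Pi+G_c^\flat+\psi(\ell)$$

is admissible on $B$, and $\bar u-u_B$ is independent of $y_I$.

We have $\bar u=u$ where $\ell\le3\rho$. By locality,

$$\mathcal N_c:=\mu_u^{-1}\{\ell<3\rho\}=\mu_{\bar u}^{-1}\{\ell<3\rho\}\subset W,$$

and $\omega_u=\omega_{\bar u}$ on this set. By Lemma 4.1, $\gamma$ is an automorphism of $\mathcal N_c$ that preserves $\omega_u$ and $\ell\circ\mu_u$. It induces a biholomorphism

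$$\mathcal N_c/\langle a\rangle\ \cong\ \mathcal N_c/\langle\tau\rangle,\tag{12}$$

which preserves $\ell$ and is an isometry where $\ell>0$.

### Step 4. Resolution and gluing

Let $\widetilde B=B\cap(\rho\widetilde\Gamma\times\Pi)$, with the lattice $N'$. There is a proper birational toric morphism

$$\pi:Y_{\widetilde B}\to Y_B/\langle\tau\rangle,$$

which is an isomorphism outside the image of $V_c$. On $\widetilde B$, put

$$\tilde u=\bar u+\rho\,\chi(\ell/\rho)\,g_c(y/\rho).$$

The difference $\tilde u-u_{\widetilde B}$ is smooth. Where $\ell\ge2\rho$, we have $\tilde u=\bar u$. Where $\ell\le3\rho$, we have

$$\tilde u=\widetilde U_\rho+u_\Pi+G_c^\flat+\text{(affine)},$$

which is positive by (10). So $\tilde u$ is admissible. The open set

$$\widetilde{\mathcal N}_c=\mu_{\tilde u}^{-1}\{\ell<3\rho\}$$

is smooth, and $\omega_{\tilde u}$ has $H>0$ on it by Lemma 2.1.

The polytopes and the potentials agree where $\ell>2\rho$. By locality, $\pi$ identifies the regions $\{\ell>2\rho\}$ of the two varieties, preserving $\ell$ and the metrics. Taking complements of the regions $\{\ell\geq 3\rho\}$ gives

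$$\widetilde{\mathcal N}_c=\pi^{-1}(\mathcal N_c/\langle\tau\rangle).$$

Together with (12), this gives a resolution $\widetilde{\mathcal N}_c\to\mathcal N_c/\langle a\rangle$. It carries a Kähler metric with $H>0$ that agrees with $\omega_u$ over $\{2\rho<\ell<3\rho\}$.

The sets $\mathcal N_c$ are disjoint and are permuted by $A$, and $\mathcal N_c$ has stabilizer $\langle a\rangle$. Choose one centre in each $A$-orbit. The corresponding sets $\mathcal N_c/\langle a\rangle$ are disjoint open subsets of $Y/A$. By Lemma 3.1, $Y/A$ is smooth away from the images of the $V_c$.

Replace each of these open sets by $\widetilde{\mathcal N}_c$. This gives a compact complex manifold $X$ and a bimeromorphic holomorphic map $X\to Y/A$. Give $X$ the metric $\omega_{\tilde u}$ on each $\widetilde{\mathcal N}_c$, and the metric $\omega_u$ on the region where all $\ell_c>2\rho$. These agree on the overlaps, and define a smooth Kähler metric with $H>0$.

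The manifold $X$ is Kähler and bimeromorphic to a projective variety. By Moishezon's theorem it is projective. It is birational to $Y/A$, and hence to $Y_0/A$. ∎

## 6. The Brauer group and the proof of Theorem A

Let $\Theta\subset\Lambda^2A^*$ be the span of the forms $\alpha_i\wedge\beta_i$.

**Proposition 6.1.** *Assume (S), and let $X$ be a projective manifold birational to $Y_0/A$. Then $\Lambda^2A^*/\Theta$ embeds in $H^3(X,\mathbb Z)$.*

*Proof.* We use two standard facts (see [CTS]).

* $\operatorname{Br}(X)$ is the subgroup of $\operatorname{Br}(\mathbb C(X))$ of classes with zero residue along every prime divisor of $X$.
* If $H^2(X,\mathcal O_X)=0$, then $\operatorname{Br}(X)\cong H^3(X,\mathbb Z)_{\rm tors}$. This applies because $X$ is unirational.

The commutator $\epsilon(a,b)/\epsilon(b,a)$ of a $2$-cocycle $\epsilon$ identifies $H^2(A,\mathbb C^*)$ with $\Lambda^2A^*$. The extension $\mathbb C(Y_0)/\mathbb C(X)$ is Galois with group $A$. So we have a homomorphism

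$$\iota:\Lambda^2A^*=H^2(A,\mathbb C^*)\longrightarrow H^2(A,\mathbb C(Y_0)^*)\subset\operatorname{Br}(\mathbb C(X)).$$

*The image of $\iota$ lies in $\operatorname{Br}(X)$.* Take the valuation of a prime divisor of $X$ and extend it to $\mathbb C(Y_0)$. Let $D\subset A$ be the decomposition group. Over the completion, $\iota(\epsilon)$ is represented by $\epsilon|_D$.

If the inertia group is trivial, the residue is obtained by applying the valuation to this cocycle. It vanishes because the values of $\epsilon$ are constants.

Otherwise, let $a\ne0$ lie in the inertia group. The centre of the valuation on $Y_0$ is an irreducible subvariety, fixed pointwise by $a$ and preserved by $D$. For $j\in J$, the fixed points of $a$ on the $j$-th factor are the $p$ coordinate points. So the centre projects to one of them. Every $b\in D$ fixes that point, so $\alpha_j(b)=0$ for all $j\in J$. By (S), $D=\langle a\rangle$. Then $H^2(D,\mathbb C^*)=0$, and the residue vanishes again.

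*The kernel of $\iota$ lies in $\Theta$.* Suppose $\epsilon(a,b)=F_a\cdot a(F_b)/F_{a+b}$ with $F_a\in\mathbb C(Y_0)^*$. Then $a\mapsto\operatorname{div}F_a$ is a $1$-cocycle in $\operatorname{Div}(Y_0)$. This is a permutation module, so its $H^1$ vanishes. Hence there is a divisor $\mathcal D$ with $\operatorname{div}F_a=a\mathcal D-\mathcal D$ for all $a$.

Write $\mathcal D=\operatorname{div}F$, where $F$ is a multihomogeneous rational function of the $t_{i,s}$, of multidegree $(d_1,\dots,d_m)$. Let $\hat a$ be the linear substitution given by (1). Then $F_a$ is a constant multiple of $\hat aF/F$. Therefore

$$\frac{\epsilon(a,b)}{\epsilon(b,a)}=\frac{\hat a\hat bF}{\hat b\hat aF}=\zeta^{\pm\sum_id_i(\alpha_i\wedge\beta_i)(a,b)},$$

with a sign independent of $a$ and $b$. So the class of $\epsilon$ lies in $\Theta$.

Thus $\operatorname{Br}(X)$ contains an $\mathbb F_p$-vector space of dimension at least $\dim(\Lambda^2A^*/\Theta)$. ∎

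### Separating actions

Let $q=p^2$ and $A=\mathbb F_q^{\,k}$ with $k\ge2$. Let $\mathcal L$ be a set of nonzero $\mathbb F_q$-linear forms $A\to\mathbb F_q$ with the following property:

$$\text{on every two-dimensional }\mathbb F_p\text{-subspace of }A,\text{ some }\lambda\in\mathcal L\text{ is injective.}\tag{13}$$

For each of the $p+1$ lines $l$ in the $\mathbb F_p$-plane $\mathbb F_q$, choose a basis $\alpha_l,\beta_l$ of $\operatorname{Hom}_{\mathbb F_p}(\mathbb F_q,\mathbb F_p)$ with $\ker\alpha_l=l$. Use the indices $i=(\lambda,l)$, and set

$$\alpha_i=\alpha_l\circ\lambda,\qquad\beta_i=\beta_l\circ\lambda.$$

This action satisfies (S). Given independent $a,b$, take $\lambda$ injective on their span, and take $l=\mathbb F_p\lambda(a)$.

Write

$$A^*\otimes_{\mathbb F_p}\mathbb F_q=A'^*\oplus A''^*,$$

where the summands consist of the $\mathbb F_q$-linear and the conjugate-linear forms. Each $\alpha_i\wedge\beta_i$ is a nonzero multiple of $\lambda\wedge\bar\lambda$, where $\bar\lambda=\lambda^p$. Hence

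$$\Theta\otimes\mathbb F_q=\operatorname{span}\{\lambda\wedge\bar\lambda:\lambda\in\mathcal L\}\subset A'^*\wedge A''^*.\tag{14}$$

### Proof of Theorem A

Take $k=2$, and let $\mathcal L$ consist of $p+2$ pairwise non-proportional forms. This is possible because $p+2\le q+1$. Their kernels meet pairwise only in $0$. An $\mathbb F_p$-plane contains only $p+1$ lines, so it meets one of these kernels trivially. Thus (13) holds.

We have $m=(p+1)(p+2)$. Theorem C gives a projective manifold $X$ with $H>0$, of dimension

$$(p-1)m=(p^2-1)(p+2).$$

For $p=2$ this is $12$.

Now $\dim\Lambda^2A^*=6$, while $\dim\Theta\le4$ by (14). By Proposition 6.1, $(\mathbb Z/p)^2\subset H^3(X,\mathbb Z)$.

The torsion subgroup of $H^3$ is a homotopy invariant, and it vanishes for stably rational projective manifolds [AM]. Taking the product with a projective space preserves both this torsion and the condition $H>0$. This gives all larger dimensions. ∎

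## 7. Proof of Theorem B

We quote two results.

**Peyre's theorem** [Pe, Theorem 2]. *Let $p$ be odd, and let $G$ be a finite group of exponent $p$ whose centre equals $V=[G,G]$. Put $A=G/V$. Let $K^2\subset\Lambda^2A^*$ be the image of the dual of the commutator map $\Lambda^2A\to V$. Put $K^3=K^2\wedge A^*$ and $S^3=(K^3)^\perp\subset\Lambda^3A$. Let $S^3_{\rm dec}$ be the span of the elements of $S^3$ of the form $\theta'\wedge a$, with $\theta'\in\Lambda^2A$ and $a\in A$. Then, for a faithful complex representation $\mathcal W$ of $G$, the group $(S^3_{\rm dec})^\perp/K^3$ embeds in the unramified cohomology group $H^3_{\rm nr}(\mathbb C(\mathcal W)^G,\mathbb Q/\mathbb Z)$.*

**The theorem of Colliot-Thélène and Voisin** [CTV]. *For a rationally connected projective manifold $X$, the stable birational invariant $H^3_{\rm nr}(\mathbb C(X),\mathbb Q/\mathbb Z)$ is isomorphic to the group of integral Hodge classes of degree $4$ modulo algebraic classes.*

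Take $p$ odd and $A=\mathbb F_q^{\,3}$, and let $\mathcal L$ be the set of all nonzero $\mathbb F_q$-linear forms. To check (13), let $a,b$ be independent over $\mathbb F_p$. If they are independent over $\mathbb F_q$, then $\lambda(a)$ and $\lambda(b)$ can be prescribed freely. Otherwise, any $\lambda$ with $\lambda(a)\ne0$ works. Let $X$ be the manifold given by Theorem C.

Let $G$ be the group generated by the linear maps (1) on $\mathcal W=(\mathbb C^p)^m$, for $a$ in an $\mathbb F_p$-basis of $A$. It lies in a product of Heisenberg groups, so it has exponent $p$. Its commutator subgroup $V$ lies in the torus $(\mathbb C^*)^m$ of scalars on the summands. We have $G/V=A$ and $K^2=\Theta$. By (S), the centre of $G$ is $V$.

Generically, $\mathcal W/G\dashrightarrow Y_0/A$ is a principal bundle under the split torus $(\mathbb C^*)^m/V$. By Hilbert's Theorem 90, $\mathcal W/G$ is birational to $X\times\mathbb P^m$.

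Polarizing $\lambda\mapsto\lambda\wedge\bar\lambda$ shows that the inclusion in (14) is now an equality. Let $A\otimes_{\mathbb F_p}\mathbb F_q=A'\oplus A''$ be the dual decomposition. Then

$$S^3\otimes\mathbb F_q=\Lambda^3A'\oplus\Lambda^3A''.$$

Frobenius exchanges $A'$ and $A''$. So a nonzero $\theta\in S^3$ has both components nonzero, and so does a nonzero $a\in A$. Hence $a\wedge\theta\ne0$, which shows that $S^3_{\rm dec}=0$.

By Peyre's theorem, $H^3_{\rm nr}(\mathbb C(X),\mathbb Q/\mathbb Z)$ contains $\Lambda^3A^*/K^3\cong(\mathbb Z/p)^2$. The manifold $X$ is unirational, hence rationally connected. The theorem of Colliot-Thélène and Voisin now gives a non-algebraic integral Hodge class in $H^4(X,\mathbb Z)$. ∎
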